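\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sU}{\mathsf U}
\newcommand{\sT}{\mathsf T}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Contour Integral Formulas for Coupled PushASEP\\ and the Two-Point Distribution of the Airy Sheet}
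\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain contour integral and Pfaffian formulas for the joint law of two copies of the PushASEP that start from different step initial conditions and run on the same clocks.
In the KPZ scaling limit, these formulas give the joint distribution of the four values $\cS(x_i,y_j)$, $i,j\in\{1,2\}$, of the Airy sheet.
It is the square root of an explicit Fredholm determinant when the thresholds satisfy the quadrangle inequality, and a single integral of a derivative of that expression covers all other thresholds.
In particular, we find the joint law of the Airy sheet at two arbitrary points, which is not accessible from the transition probabilities of the KPZ fixed point.
\end{abstract}

\section{Introduction}

\subsection{Description of the model}

Fix $p,q\ge0$ with $p+q=1$. In the \emph{PushASEP} of Borodin and Ferrari \cite{BF}, each site of $\bbZ$ holds at most one particle. We attach two independent Poisson clocks to every site $s$.
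\begin{itemize}
\item The \emph{right clock} has rate $p$. When it rings, a particle at $s$ moves to $s+1$, provided that $s+1$ is vacant.
\item The \emph{left clock} has rate $q$. When it rings, a particle at $s$ moves to $s-1$ and pushes the adjacent block of particles. Thus $s$ is vacated and the nearest vacant site on its left is filled.
\end{itemize}
The case $p=1$ is the TASEP. Running all initial conditions on the same clocks defines the \emph{basic coupling}.

In the \emph{step initial condition at $u$}, the occupied sites are those $\le u$. The $k$ rightmost particles are not affected by the others, so the evolution is well defined. We write $H_t(u,v)$ for the number of particles on sites $>v$ at time $t$. Our subject is the joint law of these variables for different values of $u$.

\subsection{Background and literature}

Exact formulas in the Kardar--Parisi--Zhang (KPZ) class are well developed for a \emph{single} initial condition. On the line, Matetski, Quastel and Remenik \cite{MQR} computed the transition probabilities of the KPZ fixed point, and multi-time distributions were found in \cite{JR,Liu}. On the ring, Prolhac \cite{Pro} and Baik--Liu \cite{BL} solved the TASEP at the relaxation time scale. Li--Saenz \cite{LS} treated the PushASEP by a rigorous Bethe Ansatz, and Baik--Liao--Liu \cite{BLL} reached general initial data for the TASEP.

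The joint evolution of \emph{several} initial conditions is described by the Airy sheet $\cS(x,y)$, the time-one marginal of the directed landscape. It was conjectured in \cite{CQR} and constructed by Dauvergne, Ortmann and Vir\'ag \cite{DOV}. Aggarwal, Corwin and Hegde \cite{ACH} proved that it is the limit of the (T)ASEP under the basic coupling. The periodic landscape was recently built by gluing copies of the full-space one \cite{ACS}. These constructions do not give closed formulas for joint distributions, even on the line.

Two families of probabilities of $\cS$ have been computable. First, the KPZ fixed point gives
\[
\bbP\big(\cS(x,y)\le f(x)+g(y)\ \text{for all }x,y\big)
\]
as a Fredholm determinant \cite{MQR,NQR}. Second, when $x_1<x_2$ and $y_1>y_2$, shift invariance \cite{BGW,Dau} reduces the law of $(\cS(x_1,y_1),\cS(x_2,y_2))$ to the Airy$_2$ process. Neither covers the case $x_1<x_2$, $y_1<y_2$. The obstruction is pointed out in \cite{MQR}, in the discussion of the two-point distribution of the Airy sheet: the thresholds $f(x_i)+g(y_j)$ fill only a three-dimensional subspace of $\bbR^4$. We know of no earlier formula for the missing direction.

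For finite systems, multi-species exclusion processes do have contour integral formulas built from divided difference operators \cite{TW,BW,BK}. The number of integrations in them grows with the system. Our starting point is a formula of this kind, and the main step is to turn it into one that has a KPZ limit.

\subsection{New results}

Fix $x_1<x_2$, $y_1<y_2$ and thresholds $a=(a_{ij})_{i,j=1}^2$, and write $\cS_{ij}=\cS(x_i,y_j)$. We normalize the sheet so that $\cS(x,y)+(x-y)^2$ has the GUE Tracy--Widom law. Almost surely, it satisfies the quadrangle inequality \cite{DOV}
\begin{equation}\label{e:quad}
\cS_{11}+\cS_{22}\ge \cS_{12}+\cS_{21}.
\end{equation}
The corresponding quantity for the thresholds is
\[
r=a_{11}+a_{22}-a_{12}-a_{21}.
\]
The KPZ fixed point covers the hyperplane $r=0$.

Let $\bullet$ range over the five labels $11,12,21,22,*$. Put $d_{ij}=y_j-x_i$, $d_*=d_{12}$ and $a_*=a_{12}+r$. Define
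\[
\Ai_{d,a}(s)=e^{\frac23d^3+d(a+s)}\Ai(a+s+d^2),
\]
and let $\cA_\bullet$ and $\cB_\bullet$ be the Hilbert--Schmidt operators on $L^2(\bbR_+)$ with kernels
\[
\cA_\bullet(s,s')=\Ai_{d_\bullet,a_\bullet}(s+s'),\qquad
\cB_\bullet(s,s')=\Ai_{-d_\bullet,a_\bullet}(s+s').
\]
For any five operators $C_\bullet$, we use the notation
\begin{equation}\label{e:bracket}
[C]=\begin{pmatrix}
0&C_{12}&C_*&C_{11}\\
-C_{12}&0&C_{22}&C_{21}\\
-C_*&-C_{22}&0&0\\
-C_{11}&-C_{21}&0&0
\end{pmatrix}.
\end{equation}
Let $G_{\delta,m}$ be the operator on $L^2(\bbR_+)$ with kernel $(4\pi\delta)^{-1/2}e^{-(s-s'-m)^2/(4\delta)}$. For $r\ge0$, let $(Z_r\varphi)(s)=\varphi(s+r)$, and set
\[
\cU=\begin{pmatrix}
I&0&0&0\\
G_{x_2-x_1,\,a_{11}-a_{21}}&I&0&0\\
0&Z_r&I&0\\
0&G_{y_2-y_1,\,a_{12}-a_{11}}&G_{y_2-y_1,\,a_{22}-a_{21}}&I
\end{pmatrix}.
\]
This operator is bounded and unipotent. We write $\cU^{-\top}$ for the transpose of its inverse.

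\begin{theorem}\label{t:sheet}
If $r\ge0$, then
\begin{equation}\label{e:F}
\bbP\big(\cS_{ij}\le a_{ij}\text{ for }i,j=1,2\big)
=F(a):=\det\Big(I+\cU^{-1}[\cB]\,\cU^{-\top}[\cA]\Big)_{L^2(\bbR_+)^4}^{1/2}.
\end{equation}
\end{theorem}

The determinant is non-negative and we take the non-negative root. Both $[\cA]$ and $\cU^{-1}[\cB]\,\cU^{-\top}$ are antisymmetric, so $F$ is a Fredholm Pfaffian.

The remaining thresholds require one more integration. Fix $a_{11},a_{22}$ and put $\sigma=a_{11}+a_{22}$. For $c+c'\le\sigma$, write $F(c,c')$ for the value of $F$ at $(a_{12},a_{21})=(c,c')$. Let $\partial^-$ denote the left derivative in the first argument.

\begin{theorem}\label{t:two}
The derivative $\partial^-F(c,\sigma-c)$ exists for almost every $c$, and
\begin{equation}\label{e:two}
\bbP\big(\cS(x_1,y_1)\le a_{11},\ \cS(x_2,y_2)\le a_{22}\big)=\int_{\bbR}\partial^-F(c,\sigma-c)\,\dd c .
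\end{equation}
Moreover, if $r<0$, then
\begin{equation}\label{e:anti}
\bbP\big(\cS_{ij}\le a_{ij}\text{ for }i,j=1,2\big)
=F(\sigma-a_{21},a_{21})+\int_{\sigma-a_{21}}^{a_{12}}\partial^-F(c,\sigma-c)\,\dd c .
\end{equation}
\end{theorem}

\begin{rem}
We comment on the scope of these results.
\begin{enumerate}
\item Together, the two theorems give the distribution function of $(\cS_{11},\cS_{12},\cS_{21},\cS_{22})$ on all of $\bbR^4$. Any two points of the plane are corners of a rectangle, so every two-point distribution of the Airy sheet is covered.
\item Theorem \ref{t:sheet} is the limit of an identity that holds for the PushASEP at every finite time and for all $p,q$; see Theorems \ref{t:fredholm} and \ref{t:limit}.
\item We do not obtain a limit formula for grids larger than $2\times2$, or for coupled processes on the ring.
\end{enumerate}
\end{rem}

\subsection{Outline of the paper}

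Section \ref{s:prelim} introduces a labelled PushASEP and its Bethe functions. Section \ref{s:results} states the finite-time formulas and their limit. In Section \ref{s:residues}, we symmetrize the contour integral into a Pfaffian and compute its residues. Section \ref{s:asymp} contains the asymptotic analysis and the proofs of Theorems \ref{t:sheet} and \ref{t:two}. Appendix \ref{a:indicator} verifies the initial condition.

\section{Preliminaries}\label{s:prelim}

\subsection{Definitions and notations}

Throughout, $w$ and $\nu$ are related variables, and $\dd\omega$ is a measure on the positively oriented circle $|w|=2$:
\[
\nu=\frac{w}{1-w},\qquad \frac1w=1+\frac1\nu,\qquad
\dd\omega=\frac{\dd w}{2\pi\ii\,w(w-1)}=-\frac{\dd\nu}{2\pi\ii\,\nu}.
\]
We view a function of $w$ as a function of $\nu$ when convenient. We set
\[
E(w)=pw+qw^{-1}-1,\qquad \Delta(\nu_1,\dots,\nu_n)=\prod_{i<j}(\nu_j-\nu_i).
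\]

The first lemma is a case of the envelope property of exclusion processes; cf.~\cite{Sep}.

\begin{lemma}\label{l:envelope}
Let $k\ge0$ and $0\le m\le u_2-u_1$. Start the PushASEP from
\[
D=\{u_1-k+1,\dots,u_1\}\cup\{u_2-m+1,\dots,u_2\}.
\]
All its particles lie to the right of $v$ at time $t$ if and only if $H_t(u_1,v)\ge k$ and $H_t(u_2,v)\ge k+m$.
\end{lemma}

\begin{proof}
Encode a finite configuration by $h(y)=\#\{\text{particles on sites}\ge y\}$. The right clock at $s$ replaces $h(s+1)$ by $\min\{h(s),h(s+2)+1\}$. The left clock at $s$ replaces $h(y)$ by $\min\{h(y),h(s+1)+s-y\}$ for all $y\le s$. Both maps commute with pointwise minima and with adding constants.

Let $D_1$ consist of the $k$ rightmost particles of the step at $u_1$, and let $D_2$ consist of the $k+m$ rightmost particles of the step at $u_2$. The identity $h_D=\min\{m+h_{D_1},h_{D_2}\}$ holds at time $0$, and hence at all times. So $h_D(v+1)=k+m$ exactly when $h_{D_1}(v+1)=k$ and $h_{D_2}(v+1)=k+m$.
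\end{proof}

\subsection{The labelled PushASEP}

Take $N$ particles with labels $1,\dots,N$, where a larger label has higher priority. A configuration is a vector $\mu=(\mu_1,\dots,\mu_N)$ of distinct sites, with $\mu_c$ the position of label $c$. The dynamics use the same clocks as before.
\begin{itemize}
\item When the right clock rings at an occupied site $s$, the particle moves to $s+1$ if that site is vacant. It exchanges places with the occupant of $s+1$ if that occupant has a smaller label. Otherwise nothing happens.
\item When the left clock rings at an occupied site $s$, the particle leaves $s$ and travels left. At each occupied site that it reaches, the larger label stays and the smaller label travels on. The move ends at the first vacant site.
\end{itemize}
For every $c$, the set of sites occupied by labels $\ge c$ evolves as the PushASEP of Section 1.1, driven by the same clocks.

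We also encode $\mu$ as a pair $(b,\tau)$. Here $b_1>\dots>b_N$ are the occupied sites, and $\tau\in S_N$ gives the label $\tau(j)$ at $b_j$. Let $s_i$ be the transposition $(i\ i{+}1)$. Write $\tau\star s_i$ for the longer of $\tau$ and $\tau s_i$, and $s_i\star\tau$ for the longer of $\tau$ and $s_i\tau$. Then:
\begin{itemize}
\item $\tau\star s_i$ rearranges the labels at $b_i,b_{i+1}$ so that the larger one is on the right;
\item $s_i\star\tau$ rearranges the labels $i,i+1$ so that $\mu_i<\mu_{i+1}$.
\end{itemize}

\subsection{Bethe functions and the master equation}

Let $s_i$ act on functions of $(w_1,\dots,w_N)$ by exchanging $w_i$ and $w_{i+1}$, and define
\begin{equation}\label{e:pi}
\pi_if=\frac{\nu_{i+1}f-\nu_i\,s_if}{\nu_{i+1}-\nu_i}
=\frac{w_{i+1}(1-w_i)f-w_i(1-w_{i+1})\,s_if}{w_{i+1}-w_i}.
\end{equation}
These are the isobaric divided differences in the variables $\nu$. We use their standard properties \cite{Mac}. They satisfy $\pi_i^2=\pi_i$ and the braid relations, so $\pi_\tau$ is defined by any reduced word of $\tau$, and
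\[
\pi_\tau\pi_i=\pi_{\tau\star s_i},\qquad \pi_i\pi_\tau=\pi_{s_i\star\tau}.
\]
The operator $\pi_i$ commutes with multiplication by $s_i$-invariant functions. For an interval $J$ of indices, let $\pi_J$ correspond to the longest permutation of $J$. Then
\begin{equation}\label{e:weyl}
\pi_{[1,n]}f=\frac1{\Delta(\nu_1,\dots,\nu_n)}\sum_{\tau\in S_n}(-1)^\tau\,\tau\Big(f\prod_{i=1}^n\nu_i^{i-1}\Big).
\end{equation}
The second form in \eqref{e:pi} shows that $\pi_i$ preserves Laurent polynomials in $w$, and that
\begin{equation}\label{e:key}
\pi_i\big(w_i^{m}w_{i+1}^{m-1}\big)=w_i^mw_{i+1}^m .
\end{equation}

The \emph{Bethe function} of $\mu=(b,\tau)$ is
\[
\Psi_\mu=\pi_\tau(w^b),\qquad w^b=\prod_jw_j^{b_j}.
\]
Note that $\pi_J\Psi_\mu=\Psi_{\mu'}$, where $\mu'$ is obtained by sorting $(\mu_c)_{c\in J}$ into increasing order. Such functions are the totally asymmetric counterparts of those in \cite{TW,BW}, and they are close to Grothendieck polynomials \cite{FK}. The next proof is short, so we include it.

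\begin{lemma}\label{l:eigen}
Let $\mathcal L$ be the generator of the labelled PushASEP, acting on $\mu$. Then
\[
\mathcal L\Psi_\mu=\Big(\sum_{c=1}^NE(w_c)\Big)\Psi_\mu .
\]
\end{lemma}

\begin{proof}
The clocks at occupied sites have total rate $N$. Also,
\[
\Big(\sum_cw_c^{\pm1}\Big)\Psi_\mu=\sum_j\pi_\tau(w^{b\pm e_j}).
\]
It therefore suffices to show that $\pi_\tau(w^{b\pm e_j})$ is the Bethe function of the configuration produced by the right or left clock at $b_j$.

For the right clock, this is clear if $b_j+1$ is vacant. If $b_{j-1}=b_j+1$, then \eqref{e:key} gives $w^{b+e_j}=\pi_{j-1}w^b$. We get the Bethe function of $(b,\tau\star s_{j-1})$, as required.

For the left clock, let $b_j,\dots,b_l$ be the maximal block of adjacent sites extending to the left from $b_j$, and put $b'=b-e_j-\dots-e_l$. Repeated use of \eqref{e:key} gives $w^{b-e_j}=\pi_j\pi_{j+1}\cdots\pi_{l-1}w^{b'}$. We get the Bethe function of $(b',\tau\star s_j\star\dots\star s_{l-1})$, which is the outcome of the push.
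\end{proof}

\subsection{Indicator functions}

Define the bilinear form
\[
\langle f,g\rangle=\int f g\prod_{i<j}\Big(1-\frac{\nu_j}{\nu_i}\Big)\prod_{c=1}^N\dd\omega(w_c).
\]
The following proposition is proved in Appendix \ref{a:indicator}.

\begin{proposition}\label{p:indicator}
For integers $\ell_1\le\dots\le\ell_N$ and every configuration $\mu$,
\[
\langle\Psi_\mu,w^{-\ell}\rangle=\mathbf 1(\mu_c>\ell_c\text{ for all }c).
\]
\end{proposition}

\section{Results}\label{s:results}

\subsection{The $N$-fold contour integral}

\begin{proposition}\label{p:Nfold}
For $\ell_1\le\dots\le\ell_N$, the labelled PushASEP started from $\mu$ satisfies
\[
\bbP_\mu\big(\mu_c(t)>\ell_c\text{ for all }c\big)=\big\langle e^{t\sum_cE(w_c)}\Psi_\mu,\ w^{-\ell}\big\rangle .
\]
\end{proposition}

\begin{proof}
Let $\chi$ be the indicator function of the event. The generator is bounded, so the left side equals $\sum_m\frac{t^m}{m!}(\mathcal L^m\chi)(\mu)$. Each $(\mathcal L^m\chi)(\mu)$ is a finite linear combination of values of $\chi$. By Proposition \ref{p:indicator} and Lemma \ref{l:eigen}, it equals $\langle(\sum_cE(w_c))^m\Psi_\mu,w^{-\ell}\rangle$. The series converges uniformly on the contours.
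\end{proof}

\subsection{Pfaffian and Fredholm formulas}

Fix integers $u_1<u_2$, $v_1\le v_2$ and $k_{ij}$, and consider the event
\[
\cE=\{H_t(u_i,v_j)\ge k_{ij}\text{ for }i,j=1,2\}.
\]
Put
\[
N=k_{21},\qquad M_x=k_{21}-k_{11},\qquad M_y=k_{21}-k_{22},\qquad
\varrho=k_{12}+k_{21}-k_{11}-k_{22}.
\]
We assume that
\begin{equation}\label{e:cond}
0\le k_{12}\le k_{11}\le k_{21},\qquad k_{12}\le k_{22}\le k_{21},\qquad M_x\le u_2-u_1,\qquad \varrho\ge0 .
\end{equation}
Note that $M_x-\varrho=k_{22}-k_{12}\ge0$. Define
\[
\phi_{ij}=w^{u_i-v_j}\nu^{1-k_{ij}}e^{tE(w)},\qquad
g_x=\nu^{M_x}(1+\nu^{-1})^{u_2-u_1},\qquad
g_y=\nu^{M_y}(1+\nu^{-1})^{v_2-v_1},
\]
and $\phi_*=\nu^\varrho\phi_{12}$. These functions satisfy
\begin{equation}\label{e:rel}
\phi_{11}=g_x\phi_{21},\qquad \phi_{22}=g_y\phi_{21},\qquad
\phi_*=g_xg_y\phi_{21},\qquad \phi_{12}=\nu^{-\varrho}g_xg_y\phi_{21}.
\end{equation}

Let $V$ be the space of quadruples $f=(f_1,f_2,f_3,f_4)$ of polynomials in $\nu$ with
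\[
\deg f_1<k_{11},\qquad \deg f_2<M_x+k_{12},\qquad \deg f_3<M_x-\varrho,\qquad \deg f_4<M_y .
\]
It has dimension $2N$, and we equip it with the monomial basis. Set
\[
\alpha(f)=g_xf_1+f_2,\qquad \beta(f)=g_y(\nu^{-\varrho}f_2+f_3)+f_4,
\]
and let $\Omega$ be the matrix of the antisymmetric form
\[
\Omega(f,f')=\int\phi_{21}\big(\alpha(f)\beta(f')-\beta(f)\alpha(f')\big)\,\dd\omega .
\]

\begin{theorem}\label{t:pfaffian}
Under \eqref{e:cond}, we have $\bbP(\cE)=|\Pf\Omega|$.
\end{theorem}

Next, we define Hankel matrices indexed by $i,j\ge0$. For any $0<R<1$, let
\[
\sA_\bullet(i,j)=\oint_{|\nu|=R}\phi_\bullet\,\nu^{i+j}\frac{\dd\nu}{2\pi\ii\nu},\qquad
\sB_\bullet(i,j)=\oint_{|\nu|=1/R}\phi_\bullet^{-1}\nu^{-i-j}\frac{\dd\nu}{2\pi\ii\nu}.
\]
The entries of $\sA_\bullet$ decay exponentially, and $\sB_\bullet$ has finitely many non-zero entries. For a Laurent series $g$ at $\nu=\infty$, let $\sT[g](i,j)$ be the coefficient of $\nu^{i-j}$ in $g$, for $i,j\ge0$. Set
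\[
\sU=\begin{pmatrix}
I&0&0&0\\
\sT[g_x]&I&0&0\\
0&\sT[\nu^{-\varrho}]&I&0\\
0&\sT[\nu^{-\varrho}g_y]&\sT[g_y]&I
\end{pmatrix}.
\]

\begin{theorem}\label{t:fredholm}
Under \eqref{e:cond}, and with the notation \eqref{e:bracket},
\[
\bbP(\cE)^2=\det\Big(I+\sU^{-1}[\sB]\,\sU^{-\top}[\sA]\Big)_{\ell^2(\bbZ_{\ge0})^4}.
\]
\end{theorem}

\begin{rem}
A small example with $\varrho=1$ can be computed by hand. Take $p=1$, $u_1=v_1=0$, $u_2=v_2=1$, $k_{21}=2$ and $k_{11}=k_{12}=k_{22}=1$. Both theorems give
\[
\bbP(\cE)=1-2te^{-t}-e^{-2t}=\tfrac13t^3+O(t^4).
\]
The leading term accounts for the two sequences of three clock rings that realize $\cE$.
\end{rem}

\subsection{Asymptotic results}

Let $T\to\infty$, and put $\kappa=\frac p4+q$ and $t=2T/(p+8q)$. Define
\[
\cS_T(x,y)=2T^{-1/3}\Big(\kappa t+(x-y)T^{2/3}-H_t\big(\lfloor2xT^{2/3}\rfloor,\lfloor2yT^{2/3}-4qt\rfloor\big)\Big).
\]
The velocity $-4q$ and the time factor $p+8q$ agree with those found on the ring in \cite{LS} at density $\frac12$.

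\begin{theorem}\label{t:limit}
For all $p,q\ge0$ with $p+q=1$ and all thresholds with $r>0$,
\[
\lim_{T\to\infty}\bbP\big(\cS_T(x_i,y_j)\le a_{ij}\text{ for }i,j=1,2\big)=F(a).
\]
\end{theorem}

\section{Symmetrization and residues}\label{s:residues}

\subsection{From the $N$-fold integral to a Pfaffian}

\begin{proof}[Proof of Theorem \ref{t:pfaffian}]
Write $k=k_{12}$ and $n=N-k$. By \eqref{e:cond}, we have $M_x,M_y\le n$. Each sign $\pm$ below depends only on the integer parameters.

\medskip\noindent\textbf{Step 1 (Choice of labels).}
Place $M_x$ particles on consecutive sites ending at $u_2$, and $k_{11}$ particles on consecutive sites ending at $u_1$. Label them $1,\dots,N$ from right to left. Sort the labels in $[1,M_x]$, then those in $[M_x+1,N]$, and finally those in $[1,n]$. Call the resulting configuration $\mu$.

In $\mu$, the $k$ labels in $[n+1,N]$ occupy the rightmost sites of the block at $u_1$. The $k_{22}-k\le M_x$ labels in $[M_y+1,n]$ occupy the rightmost sites of the block at $u_2$. Take $\ell_c=v_1$ for $c\le M_y$ and $\ell_c=v_2$ for $c>M_y$. The event $\{\mu_c(t)>\ell_c\text{ for all }c\}$ then has two parts.
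\begin{itemize}
\item All $N$ particles are to the right of $v_1$. By Lemma \ref{l:envelope}, this means that $H_t(u_1,v_1)\ge k_{11}$ and $H_t(u_2,v_1)\ge k_{21}$.
\item The $k_{22}$ highest labels are to the right of $v_2$. By the same lemma, this means that $H_t(u_1,v_2)\ge k_{12}$ and $H_t(u_2,v_2)\ge k_{22}$.
\end{itemize}
So this event is $\cE$.

\medskip\noindent\textbf{Step 2 (Symmetrization).}
We have $\pi_J\pi_i=\pi_J$ whenever $i,i+1\in J$. Hence, by \eqref{e:key}, under $\pi_J$ we may replace adjacent exponents $(m,m-1)$ by $(m,m)$. It follows that $\pi_J$ sends the monomial with exponents $(u,u-1,u-2,\dots)$ on $J$ to $\prod_{i\in J}w_i^u$. Therefore
\[
\Psi_\mu=\pi_{[1,n]}\Big(\prod_{i\le M_x}w_i^{u_2}\prod_{i>M_x}w_i^{u_1}\Big)
=\frac{D_x(\nu_1,\dots,\nu_n)}{\Delta(\nu_1,\dots,\nu_n)}\prod_{i\le n}w_i^{u_2}\prod_{i>n}w_i^{u_1},
\]
where the second equality is \eqref{e:weyl}. Here $D_x$ is the $n\times n$ determinant of the functions
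\[
1,\ \nu,\ \dots,\ \nu^{M_x-1},\qquad g_x,\ \nu g_x,\ \dots,\ \nu^{n-M_x-1}g_x
\]
evaluated at $\nu_1,\dots,\nu_n$. Define $D_y$ in the same way from $M_y$ and $g_y$.

Write $z_j=\nu_{n+j}$ for $1\le j\le k$. Then
\[
\prod_{i<j\le N}\Big(1-\frac{\nu_j}{\nu_i}\Big)
=\pm\Delta(\nu_1,\dots,\nu_n)\,\Delta(z)\prod_{i\le n,\,j\le k}(\nu_i-z_j)
\prod_{i\le n}\nu_i^{i-1}\nu_i^{1-N}\prod_{j\le k}z_j^{j-1}z_j^{1-k}.
\]
Insert these expressions in Proposition \ref{p:Nfold}, and average the integrand over permutations of $\nu_1,\dots,\nu_n$ and of $z_1,\dots,z_k$. The factor $\prod_{i\le n}\nu_i^{i-1}w_i^{-\ell_i}$ becomes $D_y\prod_{i\le n}w_i^{-v_1}/n!$, and $\prod_jz_j^{j-1}$ becomes $\Delta(z)/k!$. We obtain
\begin{equation}\label{e:sym}
\bbP(\cE)=\pm\frac1{n!\,k!}\int D_xD_y\,\Delta(z)^2\prod_{i,j}(\nu_i-z_j)
\prod_{i=1}^n\phi_{21}(\nu_i)\prod_{j=1}^k\phi_{12}(z_j)\ \dd\omega^{\otimes N}.
\end{equation}

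\medskip\noindent\textbf{Step 3 (Expansion of the Pfaffian).}
We expand $\Pf\Omega$ in the exterior algebra, as in de Bruijn's formula \cite{dB}. Let $\theta_m(\nu)\in V^*$ be the functional $f\mapsto f_m(\nu)$. Put
\[
\alpha_\nu=g_x\theta_1+\theta_2,\qquad \gamma_\nu=g_y\theta_3+\theta_4 .
\]
The functional $f\mapsto\beta(f)(\nu)$ is $g_y\nu^{-\varrho}\theta_2+\gamma_\nu$. By \eqref{e:rel}, the two-form $\Omega$ therefore equals $\Omega'+\Omega''$, where
\[
\Omega'=\int\phi_{12}\ \theta_1\wedge\theta_2\ \dd\omega,\qquad
\Omega''=\int\phi_{21}\ \alpha_\nu\wedge\gamma_\nu\ \dd\omega .
\]
The Pfaffian is the coefficient of the volume form in $\Omega^{\wedge N}/N!$. The components $f_3,f_4$ have total dimension $n$, and they appear only in $\Omega''$. So only the term $(\Omega')^{\wedge k}\wedge(\Omega'')^{\wedge n}/(k!\,n!)$ contributes.

In this term, $\bigwedge_i\gamma_{\nu_i}$ is $\pm D_y$ times the volume form of $(f_3,f_4)$. It remains to evaluate
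\[
\bigwedge_{j=1}^k\big(\theta_1(z_j)\wedge\theta_2(z_j)\big)\wedge\bigwedge_{i=1}^n\alpha_{\nu_i}
\]
on the components $(f_1,f_2)$. Let $Q(\nu)=\prod_j(\nu-z_j)$. In each of these two components, make the unitriangular change of basis to $1,\dots,\nu^{k-1},Q,\nu Q,\nu^2Q,\dots$. There are $n-M_x$ multiples of $Q$ in the first component and $M_x$ in the second. The functionals $\theta_1(z_j)$ and $\theta_2(z_j)$ vanish on these multiples. So the determinant is block triangular, with value
\[
\pm\Delta(z)^2\,D_x\prod_iQ(\nu_i).
\]
Thus $\Pf\Omega$ equals the right side of \eqref{e:sym} up to a sign.
\end{proof}

\subsection{Residue computations}

We split the contour into two circles, one of which contributes a matrix of determinant one. Related splittings for determinants appear in \cite{BO,LT}.

\begin{proof}[Proof of Theorem \ref{t:fredholm}]
The integrand of $\Omega$ is singular only at $w=0$ and $w=1$, that is, at $\nu=0$ and $\nu=\infty$. Hence $\Omega=\Omega^\infty-\Omega^0$. Here $\Omega^\infty$ and $\Omega^0$ are the integrals against $\frac{\dd\nu}{2\pi\ii\nu}$ over the positively oriented circles $|\nu|=1/R$ and $|\nu|=R$.

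The coefficients of $(f_1,\dots,f_4)$ in $\alpha$ and $\beta$ are $(g_x,1,0,0)$ and $(0,\nu^{-\varrho}g_y,g_y,1)$. By \eqref{e:rel}, $\Omega^0$ is therefore the restriction of $[\sA]$ to $V$. It remains to invert $\Omega^\infty$. All series below are expanded at $\nu=\infty$, and $P$ discards negative powers of $\nu$.

\medskip\noindent\textbf{Step 1 (Factorization).}
We have $\phi_{21}=\nu^{1-N}(1+O(\nu^{-1}))$. For $f\in V$, the Laurent polynomials $\alpha(f)$ and $\beta(f)$ have degree at most $N-1$. So their negative powers do not contribute to $\Omega^\infty$. Let $W$ be the space of polynomials of degree $<N$, and define
\[
\Theta:V\to W\oplus W,\qquad \Theta f=(P\alpha(f),P\beta(f)).
\]
Then
\[
\Omega^\infty=\Theta^\top\begin{pmatrix}0&h\\-h&0\end{pmatrix}\Theta,
\]
where $h(i,j)$ is the constant term of $\phi_{21}\nu^{i+j}$, for $0\le i,j<N$.

The entry $h(i,j)$ vanishes for $i+j<N-1$ and equals $1$ for $i+j=N-1$. Hence $\det h=\pm1$. The entry $\sB_{21}(i,j)$ is the coefficient of $\nu^{i+j}$ in $\phi_{21}^{-1}$, and it vanishes for $i+j\ge N$. Comparing coefficients in $\phi_{21}\phi_{21}^{-1}=1$ gives $h^{-1}=\sB_{21}$ on $W$.

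\medskip\noindent\textbf{Step 2 (Inverting $\Theta$).}
Define $\Xi:W\oplus W\to\bbC[\nu]^4$ by
\[
\Xi(e,e')=\Big(P\big(g_x^{-1}e-\nu^\varrho g_x^{-1}g_y^{-1}e'\big),\ e,\ P(g_y^{-1}e'),\ e'\Big).
\]
We claim that $\Xi\Theta f=\sU f$ for $f\in V$. The second and fourth components agree by definition. The three multipliers in $\Xi$ have degree $\le0$, so in the other two components we may replace $P\alpha,P\beta$ by $\alpha,\beta$. The third component is then
\[
P\big(\nu^{-\varrho}f_2+f_3+g_y^{-1}f_4\big)=\sT[\nu^{-\varrho}]f_2+f_3,
\]
because $\deg f_4<M_y$. In the first component, the terms with $f_2$ cancel, and we are left with
\[
P\big(f_1-\nu^\varrho g_x^{-1}f_3-\nu^\varrho g_x^{-1}g_y^{-1}f_4\big)=f_1 .
\]
Here we used $\deg f_3<M_x-\varrho$, $\deg f_4<M_y$ and $\varrho\le M_x$. This proves the claim.

Since $\sU$ is invertible on $\bbC[\nu]^4$, the map $\Theta$ is injective. By counting dimensions it is bijective, and $\Theta^{-1}=\sU^{-1}\Xi$. Both $\Theta$ and $\sU^{-1}\Xi$ have integer entries, so $\det\Theta=\pm1$. Hence $\det\Omega^\infty=1$.

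\medskip\noindent\textbf{Step 3 (Conclusion).}
If $g$ and $g'$ have degree $\le0$, then the $(i,j)$ entry of $\sT[g]\,\sB_{21}\sT[g']^\top$ is the coefficient of $\nu^{i+j}$ in $gg'\phi_{21}^{-1}$. The two columns of multipliers in $\Xi$ are
\[
(g_x^{-1},1,0,0)\qquad\text{and}\qquad(-\nu^\varrho g_x^{-1}g_y^{-1},0,g_y^{-1},1).
\]
Using \eqref{e:rel} entry by entry, we find
\[
\Xi\begin{pmatrix}0&h^{-1}\\-h^{-1}&0\end{pmatrix}\Xi^\top=[\sB].
\]
Therefore $\sU^{-1}[\sB]\,\sU^{-\top}$ is supported on $V\times V$, where it equals $-(\Omega^\infty)^{-1}$. By Theorem \ref{t:pfaffian},
\[
\bbP(\cE)^2=\det\Omega=\det\big(I-(\Omega^\infty)^{-1}\Omega^0\big)
=\det\big(I+\sU^{-1}[\sB]\,\sU^{-\top}[\sA]\big).\qedhere
\]
\end{proof}

\section{Asymptotics and the Airy sheet}\label{s:asymp}

\subsection{Convergence of the determinant}

Assume that $r>0$. Put $\lambda=\frac12T^{1/3}$ and
\[
u_i=\lfloor2x_iT^{2/3}\rfloor,\qquad v_j=\lfloor2y_jT^{2/3}-4qt\rfloor,\qquad
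k_{ij}=\lceil\kappa t+(x_i-y_j)T^{2/3}-a_{ij}\lambda\rceil .
\]
Then $\cE$ is the event in Theorem \ref{t:limit}. Up to errors $O(1)$,
\begin{equation}\label{e:sizes}
M_x=\tfrac12(u_2-u_1)+(a_{11}-a_{21})\lambda,\qquad
M_y=\tfrac12(v_2-v_1)+(a_{22}-a_{21})\lambda,\qquad \varrho=r\lambda .
\end{equation}
So \eqref{e:cond} holds for large $T$.

We normalize $\phi_\bullet,g_x,g_y$ to equal $1$ at $w=\frac12$, where $\nu=1$. A tilde marks the normalized functions and the matrices built from them. Let $\gamma_x,\gamma_y,C_0$ be the values of $g_x,g_y,\phi_{21}$ at this point, and set
\[
D=(C_0/\gamma_y)^{1/2}\operatorname{diag}(\gamma_x\gamma_y,\gamma_y,\gamma_y,1).
\]
By \eqref{e:rel},
\[
[\sA]=D[\tilde\sA]D,\qquad [\sB]=D^{-1}[\tilde\sB]D^{-1},\qquad \sU=D^{-1}\tilde\sU D .
\]
So the normalization does not change the determinant in Theorem \ref{t:fredholm}.

We embed $\ell^2(\bbZ_{\ge0})$ isometrically in $L^2(\bbR_+)$ by sending the $i$th basis vector to $\lambda^{1/2}\mathbf 1_{[i/\lambda,(i+1)/\lambda)}$. Operators are extended by zero on the orthogonal complement.

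\begin{lemma}\label{l:hankel}
As $T\to\infty$, we have $\tilde\sA_\bullet\to\cA_\bullet$ and $\tilde\sB_\bullet\to\cB_\bullet$ in Hilbert--Schmidt norm.
\end{lemma}

\begin{proof}
Drop the label $\bullet$, and let $\Phi(w)=pw+q/w+4q\log w-\kappa\log\nu$. Then
\begin{equation}\label{e:phitilde}
\tilde\phi(w)=e^{t(\Phi(w)-\Phi(1/2))}\,\big(4w(1-w)\big)^{-dT^{2/3}}\,\nu^{a\lambda}\,(2w)^{O(1)}\nu^{O(1)},
\end{equation}
where the exponents $O(1)$ are real and come from rounding. A computation gives
\[
\Phi'(\tfrac12)=\Phi''(\tfrac12)=0,\qquad \Phi'''(\tfrac12)=-8(p+8q).
\]
Thus, for $w=\frac12(1-\xi T^{-1/3})$ and locally uniformly in $\xi$,
\begin{equation}\label{e:local}
\tilde\phi(w)\to e^{\xi^3/3+d\xi^2-a\xi},\qquad \nu^\lambda\to e^{-\xi}.
\end{equation}

Let $K>|d|$ be a large constant, and put $\epsilon=KT^{-1/3}$ and $R=\frac12(1-\epsilon)$. For $\tilde\sA$ we integrate over $w=Re^{\ii\theta}$, and for $\tilde\sB$ over $w=1-Re^{\ii\theta}$, with $|\theta|\le\pi$. Set
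\[
\varsigma=|1-Re^{\ii\theta}|^2=(1-R)^2+2R(1-\cos\theta)\ge\tfrac14(1+\epsilon)^2 .
\]
Below, $c>0$ denotes an absolute constant and $T$ is large.

On the first circle, $\varsigma=|1-w|^2$, and
\[
\re\Phi=-\tfrac12(p+qR^{-2})\varsigma+\tfrac\kappa2\log\varsigma+\text{const}.
\]
Since $p+qR^{-2}\ge4\kappa$, we get
\[
\frac{\dd}{\dd\varsigma}\re\Phi\le\frac\kappa2\Big(\frac1\varsigma-4\Big)\le-c\epsilon .
\]
On the second circle, $\varsigma=|w|^2$, and
\[
\re\Phi=\tfrac p2\varsigma+\frac{q(1-R^2)}{2\varsigma}+\tfrac12(4q-\kappa)\log\varsigma+\text{const}.
\]
Since $(1-R^2)/\varsigma\le(3-\epsilon)/(1+\epsilon)$, we get
\[
2\frac{\dd}{\dd\varsigma}\re\Phi=p\Big(1-\frac1{4\varsigma}\Big)+\frac q\varsigma\Big(3-\frac{1-R^2}\varsigma\Big)\ge c\epsilon .
\]

On both circles, the log-modulus of the other factors in \eqref{e:phitilde} has $\varsigma$-derivative $O(T^{2/3})$, with a constant independent of $K$. Also $t\epsilon\ge KT^{2/3}/4$. So, for $K$ large enough,
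\[
|\tilde\phi(Re^{\ii\theta})|\le|\tilde\phi(R)|\,e^{-cT^{2/3}\theta^2},\qquad
|\tilde\phi(1-Re^{\ii\theta})|^{-1}\le|\tilde\phi(1-R)|^{-1}e^{-cT^{2/3}\theta^2}.
\]
The prefactors are bounded by \eqref{e:local}. Moreover, $|\nu|\le e^{-K/\lambda}$ on the first circle and $|\nu|^{-1}\le e^{-K/\lambda}$ on the second. Since $|\dd\nu/\nu|\le C\,\dd\theta$, we obtain
\begin{equation}\label{e:dom}
\lambda|\tilde\sA(i,j)|+\lambda|\tilde\sB(i,j)|\le Ce^{-K(i+j)/\lambda}.
\end{equation}

Now let $(i+j)/\lambda\to s$, and rescale $\theta$ by $T^{-1/3}$. By \eqref{e:local} and dominated convergence,
\begin{align*}
\lambda\tilde\sA(i,j)&\to\int_{K-\ii\infty}^{K+\ii\infty}e^{\xi^3/3+d\xi^2-(a+s)\xi}\frac{\dd\xi}{2\pi\ii}=\Ai_{d,a}(s),\\
\lambda\tilde\sB(i,j)&\to\int_{-K-\ii\infty}^{-K+\ii\infty}e^{-\xi^3/3-d\xi^2+(a+s)\xi}\frac{\dd\xi}{2\pi\ii}=\Ai_{-d,a}(s).
\end{align*}
Together with \eqref{e:dom}, this gives convergence of the kernels in $L^2(\bbR_+^2)$.
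\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
The function $\tilde g_x$ is the generating function of $M_x-\zeta$, where $\zeta$ is binomial with parameters $u_2-u_1$ and $\frac12$. By \eqref{e:sizes} and the central limit theorem, $(M_x-\zeta)/\lambda$ converges in law to a Gaussian with mean $a_{11}-a_{21}$ and variance $2(x_2-x_1)$. Hence the contraction $\sT[\tilde g_x]$ converges strongly to $G_{x_2-x_1,\,a_{11}-a_{21}}$. Its transpose also converges strongly.

The same argument applies to the other three off-diagonal blocks of $\tilde\sU$. For $\sT[\nu^{-\varrho}\tilde g_y]$, the limiting mean is $a_{22}-a_{21}-r=a_{12}-a_{11}$. The blocks of $\tilde\sU^{-1}$ are fixed polynomials in these four contractions. Therefore $\tilde\sU^{-1}\to\cU^{-1}$ and $\tilde\sU^{-\top}\to\cU^{-\top}$ strongly, with bounded norms.

By Lemma \ref{l:hankel}, the operators $\tilde\sU^{-1}[\tilde\sB]$ and $\tilde\sU^{-\top}[\tilde\sA]$ converge in Hilbert--Schmidt norm. Their product converges in trace norm, so the determinant in Theorem \ref{t:fredholm} converges to the one in \eqref{e:F}. The former is $\bbP(\cE)^2$, so the latter is non-negative and $\bbP(\cE)\to F(a)$.
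\end{proof}

\subsection{The Airy sheet}

We use the following result of Aggarwal, Corwin and Hegde \cite{ACH}, in the totally asymmetric case and at velocity zero. For $p=1$, the field
\[
\cS_T(x,y)=2T^{-1/3}\Big(\tfrac T2+(x-y)T^{2/3}-H_{2T}\big(\lfloor2xT^{2/3}\rfloor,\lfloor2yT^{2/3}\rfloor\big)\Big)
\]
converges to the Airy sheet in the sense of finite-dimensional distributions.

\begin{proof}[Proof of Theorem \ref{t:sheet}]
Each $\cS_{ij}$ has a density, so the left side of \eqref{e:F} is continuous in $a$. For $r>0$, the theorem follows from the result just quoted and Theorem \ref{t:limit} with $p=1$.

On $\{r\ge0\}$, the operators $\cA_\bullet,\cB_\bullet$ depend continuously on $a$ in Hilbert--Schmidt norm. The operators $\cU^{-1},\cU^{-\top}$ are uniformly bounded and strongly continuous in $a$. So $F$ is continuous there, and \eqref{e:F} extends to $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
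Let $\cE_0=\{\cS_{11}\le a_{11},\ \cS_{22}\le a_{22}\}$. By \eqref{e:quad}, we have $\cS_{12}+\cS_{21}\le\sigma$ on $\cE_0$. Equality forces $\cS_{11}=a_{11}$, so it has probability zero.

For $\delta\ge0$, the measure
\[
\bbP\big(\cE_0,\ \cS_{12}+\cS_{21}\le\sigma-\delta,\ \cS_{12}\in\dd c\big)
\]
has a density $\rho_\delta(c)$, because $\cS_{12}$ does. By the previous paragraph, $\rho_0$ is the density of $\bbP(\cE_0,\ \cS_{12}\in\dd c)$, and $\rho_{1/m}\uparrow\rho_0$ almost everywhere as $m\to\infty$.

By Theorem \ref{t:sheet}, for $\epsilon>0$,
\[
F(c,\sigma-c)-F(c-\epsilon,\sigma-c)=\bbP\big(\cE_0,\ c-\epsilon<\cS_{12}\le c,\ \cS_{21}\le\sigma-c\big).
\]
This is at most $\int_{c-\epsilon}^c\rho_0$. If $\epsilon<\delta$, it is at least $\int_{c-\epsilon}^c\rho_\delta$, since $\cS_{12}>c-\epsilon$ and $\cS_{12}+\cS_{21}\le\sigma-\delta$ imply $\cS_{21}\le\sigma-c$. The Lebesgue differentiation theorem, applied to $\rho_0$ and to each $\rho_{1/m}$, now gives
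\[
\partial^-F(c,\sigma-c)=\rho_0(c)\qquad\text{for almost every }c .
\]
Integrating over $\bbR$ gives \eqref{e:two}.

Finally, let $r<0$, so that $\sigma-a_{21}<a_{12}$. Split the event in \eqref{e:anti} according to whether $\cS_{12}\le\sigma-a_{21}$. The part where this holds has probability $F(\sigma-a_{21},a_{21})$. On the other part, the condition $\cS_{21}\le a_{21}$ already follows from $\cE_0$ and \eqref{e:quad}. So that part is $\cE_0\cap\{\sigma-a_{21}<\cS_{12}\le a_{12}\}$, and its probability is $\int_{\sigma-a_{21}}^{a_{12}}\rho_0$.
\end{proof}

\appendix
\section{Indicator functions, proof}\label{a:indicator}

We first record four properties of $\pi_i$, acting on Laurent polynomials in $w$.
\begin{enumerate}
\item[(a)] $\langle\pi_if,g\rangle=\langle f,\pi_ig\rangle$. Indeed, the weight in $\langle\cdot,\cdot\rangle$ is $1-\nu_{i+1}/\nu_i$ times an $s_i$-invariant function. Moreover,
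\[
(1-\nu_{i+1}/\nu_i)(\pi_if)\,g=(s_if)\,g-(\nu_{i+1}/\nu_i)fg,
\]
and the integral of each term is symmetric in $f$ and $g$.
\item[(b)] If $f$ has degree at most $m$ in every variable, then so does $\pi_if$.
\item[(c)] If all exponents of $w_i$ in $f$ are $\ge m+1$ and all exponents of $w_{i+1}$ are $\ge m$, then all exponents of $w_i$ and $w_{i+1}$ in $\pi_if$ are $\ge m+1$.
\item[(d)] At $w_i=1$, we have $\pi_if=s_if$.
\end{enumerate}
Properties (b)--(d) are read off from the second form in \eqref{e:pi}.

\begin{proof}[Proof of Proposition \ref{p:indicator}]
We use induction on $N$, the case $N=0$ being trivial. Write $\mu=(b,\tau)$.

\medskip\noindent\textbf{Case 1 ($b_N\le\ell_1$).}
The leftmost particle violates its condition, so the indicator is zero. By (a),
\[
\langle\Psi_\mu,w^{-\ell}\rangle=\langle w^b,\pi_{\tau^{-1}}w^{-\ell}\rangle .
\]
By (b), the second entry has degree at most $-\ell_1$ in $w_N$. The integrand, including the density of $\dd\omega$, is holomorphic for $|w_N|\ge2$. At infinity it is $O(|w_N|^{b_N-\ell_1-2})=O(|w_N|^{-2})$. So the integral vanishes.

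\medskip\noindent\textbf{Case 2 ($b_N>\ell_1$).}
Now $\mu_1>\ell_1$, and $b_i\ge\ell_1+1+N-i$ for every $i$. By (c), these lower bounds on the exponents of the variables $w_i$ are preserved by all the operators $\pi_j$. Hence every exponent of $w_1$ in $\Psi_\mu$ is at least $\ell_1+N$.

The product $\prod_{j>1}(1-\nu_j/\nu_1)\,\dd\omega(w_1)$ has a pole of order at most $N$ at $w_1=0$. So the integrand is regular there. The only remaining singularity in $w_1$ is the simple pole of $\dd\omega$ at $w_1=1$, where $1/\nu_1=0$. Taking the residue gives
\[
\langle\Psi_\mu,w^{-\ell}\rangle=\Big\langle\Psi_\mu(1,w_2,\dots,w_N),\ \prod_{c\ge2}w_c^{-\ell_c}\Big\rangle,
\]
where the form on the right is in the $N-1$ variables $w_2,\dots,w_N$.

Let $j=\tau^{-1}(1)$, and write $\tau=\tau's_1s_2\cdots s_{j-1}$. Here $\tau'$ fixes $1$, and the lengths add. Applying (d) repeatedly,
\[
(\pi_1\cdots\pi_{j-1}w^b)(1,w_2,\dots,w_N)=w^b(w_2,\dots,w_j,1,w_{j+1},\dots,w_N).
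\]
This is the monomial of the sites $b$ with $b_j$ removed. Applying $\pi_{\tau'}$, which does not involve $w_1$, shows that $\Psi_\mu(1,w_2,\dots,w_N)$ is the Bethe function of $(\mu_2,\dots,\mu_N)$. The induction hypothesis completes the proof.
\end{proof}

\end{document}
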